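\documentclass[11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Aut}{Aut}

\title{Genus bounds in pure braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every non-trivial element of a pure braid group has stable commutator length at least $1/72$, whatever the number of strands. The same bound holds for pure braids on any compact orientable surface other than the sphere. The main step is a bound for point-pushing maps that does not depend on the surface: pushing a point along a loop that is not a power of a simple loop gives a mapping class which is either conjugate to its inverse or has stable commutator length at least $1/108$.
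\end{abstract}

\section{Introduction}

Writing an element $g$ of a group $G$ as a product of $r$ commutators amounts to filling the corresponding loop with a surface of genus $r$. The \emph{stable commutator length} $\scl_G(g)$ is the rate at which the genus needed to fill $g^n$ grows with $n$; see \cite{Cal09}. A basic problem is to decide when the positive values of scl are bounded away from zero, and when one bound serves for a whole family of groups.

Free groups form such a family, with the bound $1/6$ of Culler \cite{Cul81} and the sharp bound $1/2$ of Duncan and Howie \cite{DH91}. For right-angled Artin groups, Fern\'os, Forester and Tao \cite{FFT19} obtained the bound $1/24$. Forester, Soroko and Tao \cite{FST20} extended Culler's geometric argument to these groups, and Heuer \cite{Heu19} proved the sharp bound $1/2$. Chen and Heuer \cite{CH26} have found a uniform bound for $2$--orbifold groups.

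Mapping class groups behave differently. Each of them has a gap above zero, by work of Calegari and Fujiwara \cite{CF10} and of Bestvina, Bromberg and Fujiwara \cite{BBF16}, but the constants depend on the surface. Some dependence is to be expected, since Kotschick \cite{Kot08} showed that scl vanishes on the stable mapping class group and on the commutator subgroup of the stable braid group. The aim of this paper is to show that the dependence disappears for \emph{pure} braids. Let $P_n(\Sigma)$ denote the pure braid group of a surface $\Sigma$ on $n$ strands. When $\Sigma$ is a disk this is the classical pure braid group $P_n$.

\begin{theorem}\label{Thm:1}
Let $\Sigma$ be a compact connected orientable surface other than the sphere, and let $n\ge 1$. For all non-trivial $\beta\in P_n(\Sigma)$ we have
\[ \scl_{P_n(\Sigma)}(\beta) \ \ge \ \frac1{72}. \]
\end{theorem}

To our knowledge no bound independent of $n$ was known, even for the disk. Every right-angled Artin group embeds in some $P_n$ \cite{KK15}, so Theorem~\ref{Thm:1} contains the existence of a uniform gap for right-angled Artin groups. One cannot argue in the other direction, since pure braid groups are in general not virtually special \cite{WY26}.

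Theorem~\ref{Thm:1} comes from a statement about surface groups. Let $S$ be a complete orientable hyperbolic surface of finite area. We call $G$ a \emph{geometric extension} of $\pi_1(S)$ if $\pi_1(S)$ is a normal subgroup of $G$, and conjugation by each element of $G$ restricts to an automorphism induced by a homeomorphism of $S$. The main example is the mapping class group of $S$ with a marked point, in which $\pi_1(S)$ is the subgroup of point-pushing maps.

\begin{theorem}\label{Thm:2}
Let $G$ be a geometric extension of $\pi_1(S)$, and let $g\in\pi_1(S)$ be a non-trivial element which does not represent a multiple of a simple closed geodesic. Then either $g$ is conjugate to $g^{-1}$ in $G$, in which case $\scl_G(g)=0$, or
\[
\scl_G(g) \ \ge \
\begin{cases}
\ 1/72 & \text{if $S$ has cusps,}\\
\ 1/108 & \text{if $S$ is closed.}
\end{cases}
\]
\end{theorem}

Simple closed geodesics have to be excluded; see Remark~\ref{Rem:simple}. Quasimorphisms on mapping class groups were applied to point-pushing maps by Brandenbursky and Marcinkowski \cite{BM19} and by Margalit and Putman \cite{MP18}. They use the quasimorphisms of \cite{BBF16} and \cite{CF10}, whose constants depend on $S$. The new feature of Theorem~\ref{Thm:2} is that its constants do not.

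We record three consequences. Recall that the \emph{hyperelliptic Torelli group} of a closed surface of genus at least two consists of the mapping classes that act trivially on homology and commute with a fixed hyperelliptic involution.

\begin{corollary}\label{Cor:1}
Every non-trivial element has stable commutator length at least $1/72$ in each of the following: the fundamental group of the complement of a fiber-type hyperplane arrangement, the pure mapping class group of a punctured sphere, and the hyperelliptic Torelli group in any genus.
\end{corollary}

For a closed orientable surface $\Sigma$, let $\I_n(\Sigma)$ be the group of mapping classes that fix each of $n$ marked points and act trivially on $H_1(\Sigma)$.

\begin{corollary}\label{Cor:2}
If $\Sigma$ has genus at least two, then there is $\varepsilon>0$, depending only on the genus, such that for all $n$ every non-trivial element of $\I_n(\Sigma)$ has stable commutator length at least $\varepsilon$.
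\end{corollary}

\begin{corollary}\label{Cor:3}
Let $S$ be as in Theorem~\ref{Thm:2}.
\begin{enumerate}
\item If $S$ is closed, then the stable commutator length of any inner automorphism in $\Aut(\pi_1(S))$ is either $0$ or at least $1/108$.
\item Let $G$ be the fundamental group of an $S$--bundle over a circle or over a closed orientable surface of positive genus. If $0<\scl_G(g)<1/108$, then $g$ represents a multiple of a simple closed curve in the fiber.
\end{enumerate}
\end{corollary}

We make no claim that these constants are optimal. The best constant in Theorem~\ref{Thm:1} is at most $1/2$, and we do not know whether it equals $1/2$. Nor do we know whether the constant in Corollary~\ref{Cor:2} can be made independent of the genus.

\subsection*{Methods}

By forgetting strands, we reduce Theorem~\ref{Thm:1} to the case of a braid that becomes trivial when any one strand is removed. Such a braid is a point-pushing map, and Theorem~\ref{Thm:2} applies to it.

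For Theorem~\ref{Thm:2} we let $G$ act on the circle at infinity of $S$. The lifts of simple geodesics cut this circle into ``half-spaces'', which $G$ permutes. We choose a half-space $H$ with $gH\subset H$ and count translates of the pattern $H\supset gH\supset g^2H\supset\cdots$. This follows the counting quasimorphisms of Brooks \cite{Bro81} and of Epstein and Fujiwara \cite{EF97}, and especially their version for half-spaces in cube complexes \cite{FFT19}.

Two facts are needed. The first is that a simple geodesic cannot follow the axis of $g$ for long. Calegari \cite{Cal08} used this principle to construct quasimorphisms on surface groups. We need a form in which length is measured in periods of $g$, so that the bound is absolute and is invariant under $G$. (Compare Zhang's bound \cite{Zha13} on translation lengths of point-pushing maps.) This controls the defect.

The second fact is that no translate of the pattern can run backwards along the axis of $g$ for more than a few periods. It plays the role of the non-overlapping property in \cite{Cul81,FST20}, and we use the same name. The difficulty is that $G$ does not preserve lengths on $S$, so a conjugate of $g$ may be far shorter than $g$. We get around this by measuring both elements against a simple geodesic chosen to make $g$ the shorter one. Both facts are proved in Section~\ref{Sec:NoOv}.

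\section{Preliminaries}\label{Sec:Prelim}

\begin{definition}[Stable commutator length]
For $g\in[G,G]$, let $\cl_G(g)$ be the least number of commutators with product $g$, and let $\scl_G(g)=\lim_{n\to\infty}\cl_G(g^n)/n$. If $g^m\in[G,G]$ with $m>0$, put $\scl_G(g)=\scl_G(g^m)/m$. If there is no such $m$, put $\scl_G(g)=\infty$.
\end{definition}

We have $\scl_G(g^m)=|m|\scl_G(g)$ for $m\ne0$, and homomorphisms do not increase scl. If $g$ is conjugate to $g^{-1}$, then each $g^{2n}$ is a commutator and $\scl_G(g)=0$. Lower bounds will come from the following standard estimate.

\begin{lemma}\label{Lem:qm}
Let $G$ act on a set $X$, and let $\Phi\colon X\times X\to\R$ be $G$--invariant and antisymmetric. Suppose that $D>0$ and that
\[ |\Phi(x,y)+\Phi(y,z)+\Phi(z,x)| \ \le \ D \qquad\text{for all } x,y,z\in X. \]
If there are $o\in X$ and $C\in\R$ with $\Phi(o,g^no)\ge n-C$ for all large $n$, then $\scl_G(g)\ge 1/(4D)$.
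\end{lemma}

\begin{proof}
The function $\phi(a)=\Phi(o,ao)$ satisfies $\phi(a^{-1})=-\phi(a)$ and $|\phi(ab)-\phi(a)-\phi(b)|\le D$. Hence $|\phi|\le 4rD$ on any product of $r$ commutators. It follows that $\cl_G(g^n)\ge (n-C)/(4D)$ whenever $n$ is large and $g^n\in[G,G]$.
\end{proof}

\begin{definition}[Pure braid group]
The group $P_n(\Sigma)$ is the fundamental group of the space of ordered $n$--tuples of distinct points in the interior of $\Sigma$. Forgetting some of the points defines a homomorphism to a pure braid group on fewer strands.
\end{definition}

Let $\Sigma$ be as in Theorem~\ref{Thm:1}, and let $Q$ be the set of the first $n-1$ base points. Forgetting the last strand gives the Fadell--Neuwirth exact sequence \cite{FN62}
\begin{equation}\label{Eq:FN}
1\longrightarrow \pi_1(\Sigma-Q)\longrightarrow P_n(\Sigma)\longrightarrow P_{n-1}(\Sigma)\longrightarrow 1.
\end{equation}
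By isotopy extension, conjugation by a pure braid acts on $\pi_1(\Sigma-Q)$ as a homeomorphism of $\Sigma$ that fixes the $n$ base points and is isotopic to the identity in $\Sigma$.

Now let $S=\HH/\pi$ be a complete orientable hyperbolic surface of finite area, where $\pi=\pi_1(S)$. It is convenient to use only arcs when $S$ has cusps.

\begin{definition}[Cuts, simple lines]
If $S$ is closed, a \emph{cut} is a simple closed geodesic. If $S$ has cusps, a \emph{cut} is a simple bi-infinite geodesic with both ends in cusps. A \emph{simple line} is a lift of a cut to $\HH$.
\end{definition}

The lifts of any one cut are pairwise disjoint and form a locally finite family. Throughout the paper we put
\[ k=0 \ \text{ if $S$ has cusps}, \qquad k=1 \ \text{ if $S$ is closed}. \]
A non-trivial element of $\pi$ preserves at most $k$ simple lines. Indeed, a line that it preserves must be its axis, and an axis cannot end at a parabolic point.

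Call $g\in\pi$ \emph{non-simple} if it is hyperbolic and does not represent a multiple of a simple closed geodesic. Equivalently, its axis crosses some $\pi$--translate of itself. We fix a finite set $\C$ of cuts whose complementary regions are disks, taking an ideal triangulation if $S$ has cusps. The axis of every non-simple element then crosses a lift of some cut in $\C$, and every parabolic point is an endpoint of such a lift.

\begin{definition}[Half-spaces]
Let $\Omega$ be the circle $\partial\HH$ with the countably many endpoints of simple lines removed. Each simple line divides $\Omega$ into two sets, called \emph{half-spaces}. Let $\W$ be the family of half-spaces bounded by lifts of cuts in $\C$.

Two subsets $A,B$ of a set $\Omega$ \emph{cross} if the four sets $A\cap B$, $A-B$, $B-A$ and $\Omega-(A\cup B)$ are all non-empty. Two half-spaces cross exactly when their boundary lines do.
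\end{definition}

By Nielsen's theory, an automorphism $\alpha$ of $\pi$ that is induced by a homeomorphism of $S$ determines a unique $\alpha$--equivariant homeomorphism of $\partial\HH$; see \cite[Chapter 8]{FM12}. So a geometric extension $G$ of $\pi$ acts on $\partial\HH$, extending the action of $\pi$. This action preserves the parabolic points, the endpoint pairs of axes, and the property that a pair of points is unlinked with all its $\pi$--translates. Hence $G$ acts on $\Omega$ and permutes the simple lines, the cuts and the half-spaces. It need not preserve $\C$ or $\W$.

\section{Counting chains}\label{Sec:Count}

In this section $G$ is any group acting on a set $\Omega$. We fix $g\in G$ and a subset $H\subset\Omega$ with $gH\subsetneq H$, and we write $H_j=g^jH$. We also fix integers $q\ge p\ge1$, and assume:
\begin{equation}\label{Eq:cross}
\text{every $G$--translate of $H$ crosses at most $p$ of the sets $H_j$, $j\in\Z$.} \tag{$\ast$}
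\end{equation}

\begin{definition}[Triples]
Let $X$ be the set of three-element subsets of $\Omega$. A triple $x\in X$ \emph{lies in} a set $A\subset\Omega$ if at least two of its points belong to $A$.
\end{definition}

Every triple lies in exactly one of $A$ and $\Omega-A$. If a triple lies in both $A$ and $B$, then $A\cap B\neq\emptyset$.

\begin{definition}[Runs, chains]
A \emph{run} of length $L\ge0$ is a sequence $(\gamma H_0,\gamma H_1,\dots,\gamma H_L)$ with $\gamma\in G$. Its \emph{weight} is $\max\{L-q+1,\,0\}$. It \emph{encloses} a set $A$ if $\gamma H_0\supset A\supset\gamma H_L$. Any block of consecutive terms in a run is again a run.

A \emph{chain} is a finite, possibly empty, sequence of runs in which the last term of each run contains the first term of the next. Its weight is the sum of the weights of its runs. A chain \emph{goes from $x$ to $y$} if $y$ lies in all of its terms and $x$ lies in none of them. Let $N(x,y)$ be the supremum of the weights of chains from $x$ to $y$.
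\end{definition}

The function $N$ is $G$--invariant. We will bound it from above as follows.

\begin{lemma}\label{Lem:bound}
Let $\mathcal A$ be a family of subsets of $\Omega$. Suppose that in some chain from $x$ to $y$, each run of weight $w>0$ encloses at least $w$ members of $\mathcal A$. Then the weight of the chain is at most
\[ 2\cdot\#\{\,A\in\mathcal A : \text{$y$ lies in $A$ and $x$ does not}\,\}. \]
\end{lemma}

\begin{proof}
If a run of the chain encloses $A$, then $y$ lies in $A$ and $x$ does not. If three runs of positive weight enclosed the same $A$, then the first and last terms of the middle one would both equal $A$. This is impossible because $gH\subsetneq H$.
\end{proof}

The next lemma says that $N$ behaves like distance in a tripod.

\begin{lemma}\label{Lem:tripod}
Suppose that $N$ takes finite values, and let $x,y,z\in X$. Let $R(x)$ be the largest weight of a chain that goes both from $x$ to $y$ and from $x$ to $z$. Let $R'(y)$ be the largest weight of a chain that goes both from $x$ to $y$ and from $z$ to $y$. Then
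\[ R(x)+R'(y)-p \ \le \ N(x,y) \ \le \ R(x)+R'(y)+q. \]
\end{lemma}

\begin{proof}
Take a chain from $x$ to $y$. Its terms decrease, so those in which $z$ lies form an initial segment. Cutting after this segment gives a chain counted by $R(x)$ and a chain counted by $R'(y)$. At most one run is cut in two. If it has length $L$, then the lengths of the two pieces add up to $L-1$, so their weights add up to at least $\max\{(L-q+1)-q,\,0\}$. Thus at most $q$ is lost, which proves the upper bound.

For the lower bound, take chains $c$ and $c'$ realizing $R(x)$ and $R'(y)$, and discard their runs of weight zero. We may assume that both are non-empty. Let $A$ be the last term of $c$, and let $(B_0,\dots,B_L)$ be the first run of $c'$. Then $L\ge q\ge p$. For each $j$, the triple $y$ lies in both $A$ and $B_j$, the triple $z$ lies in $A$ but not in $B_j$, and the triple $x$ lies in neither. So $A\cap B_j$, $A-B_j$ and $\Omega-(A\cup B_j)$ are non-empty. Hence either $A$ crosses $B_j$ or $B_j\subset A$. By \eqref{Eq:cross} the second case occurs for some $j\le p$, and so $B_p\subset A$. Deleting $B_0,\dots,B_{p-1}$ from $c'$ lowers its weight by at most $p$. What is left can be appended to $c$, giving a chain from $x$ to $y$.
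\end{proof}

\begin{proposition}\label{Prop:count}
Suppose that $N$ takes finite values. Suppose also that some triple $o$ lies in $H_0$ but not in $H_1$, and that $N(g^no,o)$ stays bounded as $n\to+\infty$. Then
\[ \scl_G(g) \ \ge \ \frac1{12(p+q)}. \]
\end{proposition}

\begin{proof}
Put $\Phi(x,y)=N(x,y)-N(y,x)$. Given $x,y,z$, define $R$ and $R'$ at each of the three triples as in Lemma~\ref{Lem:tripod}, and let $s$ be the sum of these six numbers. By the lemma, both
\[ N(x,y)+N(y,z)+N(z,x) \qquad\text{and}\qquad N(y,x)+N(z,y)+N(x,z) \]
belong to the interval $[s-3p,\,s+3q]$. So $\Phi$ satisfies the inequality in Lemma~\ref{Lem:qm} with $D=3(p+q)$. The run $(H_1,\dots,H_n)$ goes from $o$ to $g^no$, so $N(o,g^no)\ge n-q$. Hence $\Phi(o,g^no)\ge n-C$ for some constant $C$ and all large $n$, and Lemma~\ref{Lem:qm} applies.
\end{proof}

\subsection*{Half-spaces along an axis}

We return to the setting of Section~\ref{Sec:Prelim}, with $G$ a geometric extension of $\pi$.

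\begin{lemma}\label{Lem:finite}
For any triples $x,y$, there are only finitely many $A\in\W$ such that $y$ lies in $A$ and $x$ does not.
\end{lemma}

\begin{proof}
Regard $x$ and $y$ as ideal triangles, and choose a compact connected set $K\subset\HH$ that meets all six sides. The line bounding such an $A$ separates a side of $x$ from a side of $y$, so it meets $K$. Only finitely many lifts of cuts in $\C$ meet $K$.
\end{proof}

Let $g\in\pi$ be non-simple, with attracting and repelling fixed points $g^+$ and $g^-$. Since $\pi$ is discrete, these points belong to $\Omega$. Call a half-space \emph{forward} if it contains $g^+$ and not $g^-$. Forward half-spaces exist, and each of them satisfies $gH\subsetneq H$. The next theorem contains all the geometry that we need. Its proof occupies Section~\ref{Sec:NoOv}.

\begin{theorem}\label{Thm:Key}
Let $g\in\pi$ be non-simple, let $H$ be a forward half-space, and put $H_j=g^jH$. Let $p=k+2$ and $q=2k+4$.
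\begin{enumerate}
\item\label{k1} Every half-space crosses at most $p$ of the sets $H_j$.
\item\label{k2} If $A$ is a forward half-space and $L>p$, then the run $(H_0,\dots,H_L)$ encloses at least $L-p$ of the sets $g^iA$, $i\in\Z$.
\item\label{k3} If $\gamma\in G$ satisfies $g^+\notin\gamma H_0$ and $g^-\in\gamma H_q$, then $\gamma g\gamma^{-1}=g^{-1}$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{Thm:1}}\label{Sec:Proof1}

In this section we assume Theorem~\ref{Thm:2} and deduce Theorem~\ref{Thm:1} and the corollaries. Two lemmas rule out the exceptional cases. The first is the familiar argument behind the orderability of pure braid groups \cite{KR03}.

\begin{lemma}\label{Lem:chiral}
Let $\Sigma$ be a closed orientable surface of positive genus, and let $Q\subset\Sigma$ be finite. Let $\alpha$ be an automorphism of $\pi_1(\Sigma-Q)$ induced by an orientation-preserving homeomorphism of $\Sigma$ that fixes $Q$ pointwise and acts trivially on $H_1(\Sigma)$. Then $\alpha(g)\ne g^{-1}$ for all $g\neq1$.
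\end{lemma}

\begin{proof}
The kernel of $H_1(\Sigma-Q)\to H_1(\Sigma)$ is generated by small loops around points of $Q$, and $\alpha$ fixes their classes. So $\alpha$ acts unipotently on $H_1(\Sigma-Q)$. Each quotient of successive terms in the lower central series of $\pi_1(\Sigma-Q)$ is an equivariant image of a tensor power of $H_1(\Sigma-Q)$, so $\alpha$ acts unipotently there too. In a free group or an orientable surface group, these quotients are torsion-free and the series has trivial intersection. Hence $g$ determines an element of infinite order in one of the quotients. A unipotent map cannot send such an element to its negative.
\end{proof}

\begin{lemma}\label{Lem:Brunnian}
Let $\Sigma$ be a closed orientable surface of positive genus, and let $Q\subset\Sigma$ be finite and non-empty. Suppose that $g\in\pi_1(\Sigma-Q)$ is non-trivial, but has trivial image in $\pi_1(\Sigma-Q')$ for every proper subset $Q'\subset Q$. Then $g$ does not represent a multiple of a simple closed geodesic in a finite-area hyperbolic metric on $\Sigma-Q$.
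\end{lemma}

\begin{proof}
Suppose that $g$ represents a multiple of the simple closed geodesic $c$. Since $g$ dies in the torsion-free group $\pi_1(\Sigma)$, the curve $c$ bounds a disk in $\Sigma$. This disk contains at least two points of $Q$, because $c$ is neither trivial nor peripheral in $\Sigma-Q$. Let $Q'$ be $Q$ with one of these points removed. The disk still contains a point of $Q'$, and its complement has positive genus. So $c$ has infinite order in $\pi_1(\Sigma-Q')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:1}]
If $\Sigma$ has boundary, form a closed surface $\widehat\Sigma$ by attaching a one-holed torus to each boundary circle. For every finite set $Q$ of interior points, the inclusion $\Sigma-Q\to\widehat\Sigma-Q$ is $\pi_1$--injective. By \eqref{Eq:FN} and induction, $P_n(\Sigma)$ embeds in $P_n(\widehat\Sigma)$. So we may assume that $\Sigma$ is closed and has positive genus.

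Forgetting strands does not increase scl. We may therefore also assume that $\beta$ is non-trivial but becomes trivial when any one strand is forgotten.

If $n=1$, then $\beta\in\pi_1(\Sigma)$. This group is residually free \cite{Bau62}, so $\scl(\beta)\ge1/2$ by \cite{DH91}.

If $n\ge2$, then \eqref{Eq:FN} shows that $\beta\in\pi_1(\Sigma-Q)$, where $Q$ has $n-1$ points. The surface $S=\Sigma-Q$ carries a finite-area hyperbolic metric with cusps, and $P_n(\Sigma)$ is a geometric extension of $\pi_1(S)$. For $Q'\subset Q$, forgetting the strands based in $Q-Q'$ restricts on $\pi_1(S)$ to the natural map to $\pi_1(\Sigma-Q')$, which is a subgroup of the smaller braid group. So Lemma~\ref{Lem:Brunnian} applies to $\beta$. By Lemma~\ref{Lem:chiral}, $\beta$ is not conjugate to its inverse in $P_n(\Sigma)$. Theorem~\ref{Thm:2} now gives $\scl(\beta)\ge1/72$.
\end{proof}

\subsection*{The corollaries}

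\begin{proof}[Proof of Corollary~\ref{Cor:1}]
It is enough to embed each group in a product of classical pure braid groups.

The complement of a fiber-type arrangement is the top of a tower of bundles $M_j\to M_{j-1}$. Each of these is a pullback of a Fadell--Neuwirth bundle for the plane \cite{Coh01}. So $\pi_1(M_j)$ embeds in $\pi_1(M_{j-1})\times P_d$ for some $d$, and we conclude by induction.

The pure mapping class group of a sphere with $m\ge4$ punctures is a direct factor of $P_{m-1}$ \cite[Chapter 9]{FM12}, and it is trivial for $m\le3$.

By the Birman--Hilden theorem \cite[Chapter 9]{FM12}, the centralizer of a hyperelliptic involution in genus $h$, modulo the involution, is the mapping class group of a sphere with $2h+2$ punctures. The involution acts non-trivially on homology, and the action of a mapping class on homology modulo $2$ determines its permutation of the punctures. So the hyperelliptic Torelli group embeds in the pure mapping class group of this sphere.
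\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:2}]
We use two results of \cite{BBF16}. First, scl is bounded away from zero on the non-trivial elements of $\I_0(\Sigma)$. Second, let $G$ have finite index in a mapping class group, and let $a,b$ be disjoint essential curves in different $G$--orbits. If the product of Dehn twists $T_aT_b^{-1}$ belongs to $G$, then it has positive scl in $G$.

As before, we may assume that the non-trivial element $f\in\I_n(\Sigma)$ dies when any marked point is forgotten. The case $n=0$ is the first result above. If $n\ge2$, the proof of Theorem~\ref{Thm:1} gives the bound $1/72$, with the Birman exact sequence in place of \eqref{Eq:FN}.

If $n=1$, then $f\in\pi_1(\Sigma)$. Lemma~\ref{Lem:chiral} and Theorem~\ref{Thm:2} give the bound $1/108$ unless $f$ is a power of a simple loop $c$. There are finitely many such $c$ up to automorphisms of $\I_1(\Sigma)$, so it suffices to show that each has positive scl. If $c$ is non-separating, then the Johnson homomorphism of $\I_1(\Sigma)$ sends it to a non-zero element of a free abelian group \cite{Joh80}, and its scl is infinite. If $c$ is separating, then pushing along $c$ is $T_aT_b^{-1}$, where $a$ and $b$ are parallel copies of $c$ on either side of the marked point. The sides of $a$ and $b$ that miss the marked point carry different subspaces of $H_1(\Sigma;\Z/3)$. So the second result applies to the group $G\supset\I_1(\Sigma)$ of mapping classes acting trivially on $H_1(\Sigma;\Z/3)$.
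\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:3}]
For closed $S$, the group $\Aut(\pi_1(S))$ is a geometric extension of $\pi_1(S)$ by the Dehn--Nielsen--Baer theorem. Every simple loop is sent to its inverse by a homeomorphism, possibly orientation-reversing, so its powers have scl zero. Theorem~\ref{Thm:2} covers all other elements.

In the second statement, $G$ is a geometric extension of the fiber group. An element with non-trivial image in the fundamental group of the base has scl at least $1/2$. So $g$ belongs to the fiber group, and Theorem~\ref{Thm:2} applies.
\end{proof}

\section{Proof of Theorem \ref{Thm:2}}\label{Sec:Proof2}

Assume that $g$ is not conjugate to $g^{-1}$ in $G$. By hypothesis $g$ is either non-simple or parabolic. In each case we verify the assumptions of Proposition~\ref{Prop:count}.

\subsection*{Non-simple elements}

Take $H$, $p$ and $q$ as in Theorem~\ref{Thm:Key}. Part~(\ref{k1}) of that theorem gives \eqref{Eq:cross}.

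Consider a run $(\gamma H_0,\dots,\gamma H_L)$ with $L\ge q$. The element $\gamma g\gamma^{-1}\in\pi$ is non-simple, so some $B\in\W$ contains $\gamma g^+$ and not $\gamma g^-$. Apply part~(\ref{k2}) to $A=\gamma^{-1}B$. It shows that the run encloses at least $L-p\ge L-q+1$ of the sets $(\gamma g\gamma^{-1})^iB$, all of which belong to $\W$. By Lemmas~\ref{Lem:bound} and~\ref{Lem:finite}, $N$ takes finite values.

Choose $\xi\in H_0-H_1$ and let $o=\{g^-,g^+,\xi\}$. Then $o$ lies in $H_0$ but not in $H_1$, and $g^no=\{g^-,g^+,g^n\xi\}$. Let $n>p$, and let $A$ be a term of a chain from $g^no$ to $o$. Since $o$ lies in $A$ and $g^no$ does not, $A$ contains exactly one of $g^+$ and $g^-$, contains $\xi$, and omits $g^n\xi$. If $g^+\in A$, then the four points $g^+$, $\xi$, $g^n\xi$, $g^-$ show that $A$ crosses each of $H_1,\dots,H_n$, contrary to \eqref{Eq:cross}. So every term of the chain contains $g^-$ and omits $g^+$. By part~(\ref{k3}), no run of the chain has length $q$ or more. Therefore $N(g^no,o)=0$.

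Proposition~\ref{Prop:count} gives
\[ \scl_G(g) \ \ge \ \frac1{12(p+q)} \ = \ \frac1{36(k+2)}, \]
which is $1/72$ if $S$ has cusps and $1/108$ if $S$ is closed.

\subsection*{Parabolic elements}

Replacing $g$ by a root, we may assume that it generates the stabilizer in $\pi$ of its fixed point. Choose upper half-plane coordinates in which $g(z)=z+1$ and the vertical line over $0$ is a simple line. In what follows, intervals are understood to be intersected with $\Omega$. Let $H=(0,\infty)$, so that $H_j=(j,\infty)$, and take $p=1$ and $q=2$.

A vertical line crosses no other vertical line. A non-vertical simple line does not cross its translate under $g$, so its endpoints are at most $1$ apart and at most one integer is strictly between them. This gives \eqref{Eq:cross}.

Consider a run $(\gamma H_0,\dots,\gamma H_L)$. Some lift of a cut in $\C$ ends at the parabolic point $\gamma\infty$, and $\gamma^{-1}$ carries this lift to a vertical line. After translating the lift by a power of $\gamma g\gamma^{-1}$, we may assume that the vertical line stands over a point $t\in(0,1]$. The run then encloses the $L$ sets
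\begin{equation}\label{Eq:walls}
\gamma\bigl((t+j,\infty)\bigr)\in\W, \qquad 0\le j<L,
\end{equation}
whose boundary lines all end at $\gamma\infty$. By Lemmas~\ref{Lem:bound} and~\ref{Lem:finite}, $N$ takes finite values.

Let $o$ be a triple of points in $(0,1)$, and suppose that the run above belongs to a chain from $g^no$ to $o$, where $n>0$. We claim that $\gamma\infty\neq\infty$. Otherwise $\gamma g\gamma^{-1}=g^{\pm1}$, and so $\gamma$ commutes with $g$ by our assumption. Then $\gamma H$ is a half-line that $g$ maps into itself, so it is unbounded to the right. Since $o$ lies in it, so does $g^no$, a contradiction.

By the claim, at most one of the sets \eqref{Eq:walls} has a vertical boundary line. So the run encloses at least $L-1$ members of the family $\W'\subset\W$ of half-spaces with non-vertical boundary line. Suppose that $o$ lies in some $A\in\W'$ and $g^no$ does not. One of $A$ and $\Omega-A$ is a bounded interval belonging to $\W'$, and either $o$ or $g^no$ lies in this interval.

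Let $C$ be the number of bounded intervals in $\W'$ in which $o$ lies. These intervals have length at most $1$, so $g^2o$ lies in none of them, and $C$ is finite by Lemma~\ref{Lem:finite}. By translation, the corresponding number for $g^no$ is also $C$. So there are at most $2C$ choices of $A$, and Lemma~\ref{Lem:bound} gives $N(g^no,o)\le4C$ for all $n>0$.

Proposition~\ref{Prop:count} gives $\scl_G(g)\ge1/36$. This completes the proof of Theorem~\ref{Thm:2}.

\begin{remark}\label{Rem:simple}
Let $g$ represent a non-separating simple closed geodesic. The Dehn twist about it induces an automorphism $T$ of $\pi$ with $T(g)=g$ and $T(x)=xg$ for a suitable $x\in\pi$. In $G=\pi\rtimes\langle T\rangle$, every power $g^n=x^{-1}T^nxT^{-n}$ is a commutator, so $\scl_G(g)=0$. Yet $g$ is not conjugate to $g^{-1}$, because $G$ fixes its non-zero class in $H_1(S)$. So Theorem~\ref{Thm:2} fails for simple closed geodesics.
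\end{remark}

\section{The non-overlapping property}\label{Sec:NoOv}

It remains to prove Theorem~\ref{Thm:Key}. Let $c$ be a cut and let $f\in\pi$ be non-simple. Write $i(f,c)$ for the number of $\langle f\rangle$--orbits of lifts of $c$ that cross the axis of $f$. If this number is positive, then those lifts form a bi-infinite sequence along the axis, and $f$ shifts the sequence by $i(f,c)$ places. For $\gamma\in G$ we have $i(\gamma f\gamma^{-1},\gamma c)=i(f,c)$.

The lifts of $c$ are the edges of a tree $T_c$, whose vertices are the complementary regions in $\HH$. A geodesic of $\HH$ that is not a lift of $c$ traces out a geodesic path in $T_c$. In particular, the lifts of $c$ crossed by each of two geodesics are consecutive along both. We begin with a version of the standard fact that axes in a tree cannot overlap for long.

\begin{lemma}\label{Lem:overlap}
Let $f,f'\in\pi$ be non-simple, and put $a=i(f,c)$ and $a'=i(f',c)$. Suppose that $M$ lifts of $c$ cross both axes. If $M>a+a'+k$, or if $a=a'$ and $M>a+k$, then $f$ and $f'$ have the same axis.
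\end{lemma}

\begin{proof}
Let $e_1,\dots,e_M$ be consecutive lifts that cross both axes. Inverting $f$ or $f'$ if necessary, we have $fe_j=e_{j+a}$ and $f'e_j=e_{j+a'}$ whenever the indices are at most $M$. In the first case, $ff'$ and $f'f$ agree on $e_1,\dots,e_{k+1}$. In the second case, $f$ and $f'$ agree on these lines. A non-trivial element of $\pi$ preserves at most $k$ simple lines, so in both cases $f$ and $f'$ commute.
\end{proof}

\begin{proposition}\label{Prop:follow}
Let $g\in\pi$ be non-simple with axis $\ell$, and let $c$ be a cut with $a=i(g,c)>0$. Then a simple line crosses at most $2a+k$ of the lifts of $c$ that cross $\ell$.
\end{proposition}

\begin{proof}
Choose $u\in\pi$ such that $u\ell$ crosses $\ell$. The lines traced out by $\ell$ and $u\ell$ in $T_c$ intersect. By Lemma~\ref{Lem:overlap}, applied to $g$ and $ugu^{-1}$, their intersection is a segment with at most $a+k$ edges, possibly a single vertex. Let $e,e'$ be the edges traversed by $\ell$ immediately before and after this segment, and let $d,d'$ be the corresponding edges for $u\ell$.

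The four half-planes that lie beyond $e,e',d,d'$, as seen from the segment, are pairwise disjoint. So are the four open intervals that they cut out of $\partial\HH$. The first two intervals contain the endpoints of $\ell$ and the last two contain the endpoints of $u\ell$. Since $\ell$ crosses $u\ell$, the two pairs of intervals alternate around the circle. Hence every geodesic that crosses both $e$ and $e'$ crosses every geodesic that crosses both $d$ and $d'$.

Along $\ell$, the block of lifts from $e$ to $e'$ has at most $a+k+2$ members, and so does the block from $u^{-1}d$ to $u^{-1}d'$. Since $g$ shifts by $a$ places, any $2a+k+1$ consecutive lifts along $\ell$ include a $\langle g\rangle$--translate of each of these blocks. Suppose that a simple line $\lambda$ crosses this many. Then there are $r,s\in\Z$ such that $g^r\lambda$ crosses $e$ and $e'$, while $ug^s\lambda$ crosses $d$ and $d'$. So two $\pi$--translates of $\lambda$ cross each other, which is impossible.
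\end{proof}

The next lemma lets us compare $g$ with any of its conjugates in $G$.

\begin{lemma}\label{Lem:choice}
Let $g\in\pi$ be non-simple and let $g'=\gamma g\gamma^{-1}$ with $\gamma\in G$. Then there is a cut $c$ with $i(g',c)>0$ and $i(g',c)\ge i(g,c)$.
\end{lemma}

\begin{proof}
For each $G$--translate $\C'$ of $\C$, the sum $\sum_{c\in\C'}i(g,c)$ is a positive integer. Choose $\C'$ to minimize it. Then
\[ \sum_{c\in\C'}i(g',c) \ = \ \sum_{c\in\gamma^{-1}\C'}i(g,c) \ \ge \ \sum_{c\in\C'}i(g,c) \ > \ 0. \]
Discard the cuts $c\in\C'$ with $i(g',c)=0$. Some cuts remain, the sum of the numbers $i(g',c)$ is unchanged, and the sum of the numbers $i(g,c)$ does not increase. So one of the remaining cuts has $i(g',c)\ge i(g,c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Key}]
Let $\ell$ be the axis of $g$.

(\ref{k1}) The half-space $H$ is bounded by a lift of some cut $c$, and $a=i(g,c)\ge1$. A simple line that crosses the boundary lines of $p+1$ of the sets $H_j$ also crosses all the lifts of $c$ that come between them along $\ell$. This makes at least $pa+1\ge2a+k+1$ lifts, contradicting Proposition~\ref{Prop:follow}.

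(\ref{k2}) The sets $H_j$ shrink to $g^+$ as $j\to+\infty$, and their complements shrink to $g^-$ as $j\to-\infty$. So there is a largest $j$ with $A\subset H_j$. After replacing $A$ by a $\langle g\rangle$--translate, we may assume that this $j$ is $0$. By (\ref{k1}), one of $H_1,\dots,H_{p+1}$ does not cross $A$. This set does not contain $A$, and like $A$ it contains $g^+$ and omits $g^-$. It must therefore be contained in $A$. Thus
\[ H_0 \ \supset \ A \ \supset \ H_{p+1}, \]
and the run encloses the $L-p$ distinct sets $g^iA$ with $0\le i<L-p$.

(\ref{k3}) Let $g'=\gamma g\gamma^{-1}$. Choose a cut $c$ by Lemma~\ref{Lem:choice}, and put $a=i(g,c)$ and $a'=i(g',c)$, so that $a'\ge\max\{a,1\}$. Take a lift of $c$ that crosses the axis of $g'$, and let $B$ be its half-space containing $\gamma g^+$. Applying (\ref{k2}) to $\gamma^{-1}B$, we find at least $q-p=k+2$ translates $B'$ of $B$ under $\langle g'\rangle$ with
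\[ \gamma H_0 \ \supset \ B' \ \supset \ \gamma H_q. \]
By hypothesis each such $B'$ contains $g^-$ and omits $g^+$, so its boundary line crosses $\ell$. There are $a'$ orbits from which to choose $B$. So the number of lifts of $c$ that cross the axes of both $g$ and $g'$ is at least
\[ (k+2)\,a' \ \ge \ 2a'+k. \]
If $a<a'$, this exceeds $a+a'+k$. If $a=a'$, it exceeds $a+k$. In either case Lemma~\ref{Lem:overlap} shows that $\ell$ is the axis of $g'$.

It follows that $\gamma$ normalizes the stabilizer of $\ell$ in $\pi$. This group is infinite cyclic, so $g'=g^{\pm1}$. The attracting fixed point $\gamma g^+$ of $g'$ belongs to $\gamma H_0$, and $g^+$ does not. Therefore $g'=g^{-1}$.
\end{proof}

\end{document}
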